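\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\sk}{\sqrt\kappa\,}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large The exact weak coupling string tension of compact QED$_3$ with $\theta$ term.}

\bigskip
{\sc Abstract}
\end{center}
We study three dimensional compact lattice QED with the Villain action, coupled through a $\theta$ term to an axionic field of arbitrary mass. We prove that at weak coupling the string tension is asymptotically equal to the energy of a classical kink made of the dual photon and the axion. At $\theta=0$ this establishes the semiclassical value $8m_D/\beta$, where the theorem of G\"opfert and Mack gives a lower bound with an unspecified constant. We also find the leading $\theta$ dependence of the vacuum energy. At all couplings the area law holds, and an axion without a bare mass remains massless.

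\section{Introduction.}

Compact QED$_3$ is the simplest gauge theory in which instantons confine electric charge. Polyakov \cite{Pol} showed that its monopoles form a plasma with a Debye mass $m_D$, and that the confining string is a kink of the dual photon. With $\beta=4\pi^2/g^2$, the classical tension of the kink is $8m_D/\beta$. The lattice form of the argument is due to Banks, Myerson and Kogut \cite{BMK}.

G\"opfert and Mack \cite{GM} proved confinement at all couplings for the Villain action. At weak coupling they bounded the tension below by ${\rm const}\cdot m_D/\beta$. Further bounds were given by Ito \cite{Ito}. Recently Tomar \cite{Tom} proved the area law for the Wilson action, with a lower bound exponentially smaller than the expected tension. To our knowledge the coefficient $8$ has remained a semiclassical prediction; see \cite{ABS} for a recent account.

The $\theta$ dependence of the theory was considered by Vergeles \cite{Ver}. Brown and Kogan \cite{BK} introduced a $\theta$ term which couples the photon to a scalar field with expectation value $\eta$. From a variational wavefunctional they found that the vacuum energy and the string tension are independent of $\theta$ at leading order. Their tension for charge $n$ is $\pi^2n^2m/\beta$, where $m$ is the photon mass. They also found a scalar mass proportional to $\theta$ when the scalar potential vanishes. Anber and Shifman \cite{AS} later treated a massless axion semiclassically, and found a massless mode and a reduced tension.

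We shall determine the tension of the lattice theory without a variational or saddle point approximation. As in the calculation of \cite{BK}, the scalar potential is taken to be quadratic, with mass $\mu\ge0$. In lattice units let $v_\mu=(-\Delta+\mu^2)^{-1}(0,0)$ on $\Z^3$, so that $v_0=0.2527\ldots$, and put
\begin{equation}\label{par}
\kappa=\frac{4\theta^2g^2}{\eta^2},\qquad
z=e^{-\frac\beta2(v_0+\kappa v_\mu)},\qquad
m^2=2\beta z,\qquad \rho=\frac\mu m .
\end{equation}
At $\theta=0$, $m$ is the mass $m_D$ of \cite{GM}. Write $U(u)=1-\cos u$ and define
\begin{equation}\label{T}
T_n(\kappa,\rho)=\inf\int_{-\infty}^{\infty}dt\,
\Big[\tfrac12\dot s^2+\tfrac12\dot\chi^2+\tfrac12\rho^2\chi^2+U(s+\sk\chi)\Big].
\end{equation}
The infimum is over Lipschitz profiles $(s,\chi)$ equal to $(0,0)$ near $-\infty$ and to $(2\pi n,0)$ near $+\infty$. Let $W$ be the infinite volume expectation of an $R_1\times R_2$ Wilson loop of charge $n$, as defined in section 3.

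\medskip\noindent
{\bf Theorem.} {\it Fix an integer $n\ge1$ and numbers $\kappa_0\ge0$, $\ep>0$. There is a $\beta_0$ such that for all $\beta\ge\beta_0$, $\kappa\le\kappa_0$ and $\mu\ge0$,
\begin{equation}\label{main}
\Big|\log W+\frac m\beta\,T_n(\kappa,\rho)R_1R_2\Big|
\le\ep\,\frac m\beta R_1R_2+C_*(R_1+R_2),
\end{equation}
where $C_*$ does not depend on $R_1$ or $R_2$.}

\medskip
The loop may therefore be made infinite before the coupling is made weak. If $\tau_n$ is any limit point of $-\log W/(R_1R_2)$ as $R_1,R_2\to\infty$, then $\tau_n=(T_n+o(1))\,m/\beta$. In particular,
\begin{equation}\label{special}
\tau_n\sim\frac{8n\,m_D}{\beta}\quad(\theta=0),\qquad\qquad
\tau_n\sim\frac{8n\,m}{\beta\sqrt{1+\kappa}}\quad(\mu=0).
\end{equation}
These are the values predicted by the classical calculations of \cite{Pol} and \cite{AS}.

Treating short distances by a Mayer expansion and long distances by a Peierls argument goes back to Brydges and Federbush \cite{BF} and to \cite{GM}. Two further steps allow us to keep the exact constant. We use a correlation inequality to pass to a nearest neighbour block model with almost the same stiffness and fugacity. We then remove the string from this model by a change of variables which recovers almost all of its classical action.

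In the next section we describe the one dimensional problem (\ref{T}). In the third section we define the model and derive the results which hold at all couplings. In the fourth we evaluate the vacuum energy and bound the tension from above. The matching lower bound is proved in the fifth section. Two technical estimates are left to the appendices.

Throughout, $(\cdot,\cdot)$ and $|\cdot|$ are the $\ell^2$ product and norm, and $|\cdot|_1$ is the $\ell^1$ norm. Constants $C$ depend only on $n$ and $\kappa_0$. The symbol $o(\cdot)$ refers to $\beta\to\infty$. It is uniform in $\kappa\le\kappa_0$, $\mu$, the volume, the loop and the fields.

\section{A one dimensional kink problem.}

We first collect the properties of $T_n$. Since $\sqrt{U(u)}=\sqrt2\,|\sin(u/2)|$ is subadditive, for any $t>0$ we have
\begin{equation}\label{U}
U(u+w)\le(1+t)U(u)+\tfrac12(1+t^{-1})w^2 .
\end{equation}
For $\rho>0$ the choice $t=\kappa/\rho^2$ gives
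\begin{equation}\label{U2}
U(s)\le(1+\kappa/\rho^2)\big[U(s+\sk\chi)+\tfrac12\rho^2\chi^2\big].
\end{equation}
Reflecting and concatenating profiles shows that
\begin{equation}\label{sub}
T_0=0,\qquad T_{-n}=T_n,\qquad T_{n+n'}\le T_n+T_{n'} .
\end{equation}

For a single field, $\frac a2\dot u^2+a'U(u)\ge2\sqrt{aa'}\,|\dot u\sin(u/2)|$. The infimum of the energy for passing from $0$ to $2\pi n$ is therefore $8n\sqrt{aa'}$, and it is approached by $n$ well separated kinks. We apply this to $u=s+\sk\chi$, using $\dot s^2+\dot\chi^2\ge\dot u^2/(1+\kappa)$, and also to $s$, using (\ref{U2}). Together with the trial choice $\chi=0$, this gives for $n\ge1$
\begin{equation}\label{Tb}
\frac{8n}{\sqrt{1+\kappa\min(1,\rho^{-2})}}\le T_n(\kappa,\rho)\le8n .
\end{equation}
At $\rho=0$ the lower bound is exact. To see this, take $\chi=\sk u/(1+\kappa)$ across the kinks, and then return $\chi$ to zero arbitrarily slowly at fixed $u$.

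With the convention $T_n(\kappa,\infty)=8n$, the function $T_n$ is continuous on the compact set $[0,\kappa_0]\times[0,\infty]$. At $0<\rho<\infty$, by (\ref{U}), a small change of parameters multiplies the integrand by a factor uniformly close to one. At $\rho=\infty$ continuity follows from (\ref{Tb}). At $\rho=0$ it follows from (\ref{Tb}) and the upper semicontinuity of an infimum of continuous functions.

\section{The lattice theory with a $\theta$ term.}

\subsection{The action and the monopole gas.}

We take the gauge theory in a box with free boundary conditions, and label its elementary cubes by the sites of a box $\Lambda\subset\Z^3$. Plaquettes then correspond to the edges of $\Z^3$ which touch $\Lambda$. Functions on $\Lambda$ are extended by zero, and $-\Delta=\nabla^*\nabla$ is the Dirichlet Laplacian.

The Villain field strength $F=dA+2\pi k$, with $k$ integer valued, is a real function on these edges. It satisfies $\nabla^*F=2\pi q$, where $q\in\Z^\Lambda$ is the monopole charge. The integral over $A$ and the sum over $k$ amount to a sum over $q$ and a Lebesgue integral over the divergence free part of $F$. Let $\phi\in\mathbb R^\Lambda$ be the deviation of the scalar from $\eta$. The lattice form of the Euclidean action of \cite{BK} is
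\begin{equation}
S=\frac{|F|^2}{2g^2}+\frac12|\nabla\phi|^2+\frac{\mu^2}2|\phi|^2+\frac{2i\theta}\eta(\nabla\phi,F).
\end{equation}
Let $J$ be the indicator of the edges from $(x_1,x_2,0)$ to $(x_1,x_2,1)$ with $1\le x_i\le R_i$. The Wilson loop is $W_\Lambda=\langle e^{in(J,F)}\rangle$. We write $j=2\pi nJ$.

Put $G_\mu=(-\Delta+\mu^2)^{-1}$. The gradient part of $F$ is $2\pi\nabla G_0q$, and the $\theta$ term is $\pm i\sqrt{\beta\kappa}\,(\phi,q)$. The Gaussian integrals leave a factor independent of $\theta$, multiplied by
\begin{equation}
Z_{\rm mon}=\sum_{q\in\Z^\Lambda}e^{-\frac12(q,Vq)},\qquad V=\beta(G_0+\kappa G_\mu).
\end{equation}
With $\Omega=G_0\nabla^*j$ and $j_\perp=j-\nabla\Omega$, the same integrals give
\begin{equation}\label{Wmon}
W_\Lambda=e^{-|j_\perp|^2/2\beta}\,\big\langle e^{i(q,\Omega)}\big\rangle_{\rm mon}.
\end{equation}
Here $j_\perp$ is orthogonal to all gradients.

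\subsection{The dual representation and a comparison inequality.}

For positive definite matrices $A$ and $B$,
\begin{equation}\label{conv}
\big(h,(A+\kappa B)^{-1}h\big)=\min_{s+\sk\chi=h}\big[(s,A^{-1}s)+(\chi,B^{-1}\chi)\big].
\end{equation}
Poisson summation of (\ref{Wmon}) therefore gives $W_\Lambda=Z_Q(j)/Z_Q(0)$, where
\begin{align}
Z_Q(j)&=\sum_{h\in(2\pi\Z)^\Lambda}e^{-Q(h,j)/2\beta},\nonumber\\
Q(h,j)&=\min_{s+\sk\chi=h}\big[|\nabla s-j|^2+|\nabla\chi|^2+\mu^2|\chi|^2\big].\label{Q}
\end{align}

We shall use a known inequality of Ginibre type; see \cite{FP,RS}. Let $Q\ge Q'\ge0$ be any two quadratic forms in $(h,j)$ which are positive definite in $h$ at $j=0$. Then
\begin{equation}\label{gin}
Z_Q(j)/Z_Q(0)\le Z_{Q'}(j)/Z_{Q'}(0).
\end{equation}
We recall the proof. Write $Q-Q'$ as a sum of squares of linear forms $f$, and set $Q_t=Q'+t(Q-Q')$. Let $h$ and $h'$ be independent, with the weights of $Z_{Q_t}(j)$ and $Z_{Q_t}(0)$ respectively. The $t$ derivative of the logarithm of the ratio is $-1/2\beta$ times a sum of terms
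\[
\langle f(h,j)^2-f(h',0)^2\rangle=\langle f(h+h',j)\,f(h-h',j)\rangle .
\]
Now $Q_t(h,j)+Q_t(h',0)=\frac12Q_t(h+h',j)+\frac12Q_t(h-h',j)$. Given their common class modulo $4\pi$, the fields $h+h'$ and $h-h'$ are thus independent and identically distributed. Each term is an average of squares, which proves (\ref{gin}).

The box can be shrunk by adding $t(s_x^2+\chi_x^2)$ inside the minimum in (\ref{Q}) at the unwanted sites and sending $t\to\infty$. Hence $W_\Lambda$ increases with $\Lambda$, and $W=\lim W_\Lambda\le1$ exists.

Let $W^0_\beta$ denote the loop at $\theta=0$. By (\ref{gin}) it increases with $\beta$. Since $(1+\kappa)^{-1}|\nabla h-j|^2\le Q\le|\nabla h-j|^2$, we also have
\begin{equation}\label{sand}
W^0_\beta\le W\le W^0_{\beta(1+\kappa)} .
\end{equation}
The area law at $\theta=0$ and large $\beta$, from \cite{GM} or from (\ref{main}), thus implies the area law for every $g$, $\theta$ and $\mu$.

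\subsection{The axion propagator.}

Gaussian integration over $\phi$ gives the matrix identity
\[
\langle\phi\phi\rangle=G_\mu-\beta\kappa\,G_\mu\langle qq\rangle G_\mu .
\]
A periodised Gaussian has positive Fourier coefficients, so it is largest at the origin. Completing the square then shows that $\langle e^{(q,f)}\rangle\le e^{\frac12(f,V^{-1}f)}$ for real $f$. Hence $0\le\langle qq\rangle\le V^{-1}$. As $G_0$ and $G_\mu$ commute, we obtain at all couplings
\begin{equation}\label{prop}
\big(-(1+\kappa)\Delta+\mu^2\big)^{-1}\le\langle\phi\phi\rangle\le(-\Delta+\mu^2)^{-1}.
\end{equation}
Take $\mu=0$ and any infinite volume limit. By (\ref{prop}), the sum of $\langle\phi_x\phi_y\rangle$ over $x,y$ in a cube of side $R$ grows as $R^5$. Exponential decay would give $O(R^3)$. The monopoles therefore generate no mass gap for $\phi$, whatever the value of $\theta$.

\section{The variational bounds.}

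\subsection{Summation over short distances.}

Let $G^\infty_\mu$ and $V^\infty$ be the kernels $G_\mu$ and $V$ on all of $\Z^3$, and put $N=\lceil\beta^3\rceil$. Consider a symmetric matrix $K\ge\beta/12$ on a finite set $D\subset\Z^3$, with $K(x,y)=0$ for $|x-y|_1>N$. We call $x\in D$ {\it regular} if
\[
(q,Kq)\ge(q,V^\infty q)-|q|_1^2
\]
for all $q\in\Z^D$ supported within distance $\beta^4$ of $x$. For real $\xi$ put
\[
Z_K(\xi)=\sum_{q\in\Z^D}e^{-\frac12(q,Kq)+i(q,\xi)} .
\]
It is shown in appendix A that for large $\beta$ this is positive, and that
\begin{equation}\label{may}
\log Z_K(\xi)=2\sum_xe^{-K(x,x)/2}\cos\xi_x+\sum_\gamma w_\gamma\cos(q_\gamma,\xi).
\end{equation}
Each cluster $\gamma$ has a non-empty support $D_\gamma$ and a size $n_\gamma\ge1$. Its integer charge $q_\gamma$ is supported in $D_\gamma$, with $|q_\gamma|_1\le n_\gamma$. The coefficients satisfy
\begin{equation}\label{rem}
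\sum_{\gamma:\,x\in D_\gamma}n_\gamma^2|w_\gamma|\le
\begin{cases}1&\text{for all }x,\\ o(z)&\text{for regular }x.\end{cases}
\end{equation}

To apply this to $V$, set $P=1+\Delta/12$ and $a_k=12^k/(12+\mu^2)^{k+1}$. Then $0<P\le1$ and
\begin{equation}\label{split}
G_\mu=K_\mu+L_\mu,\qquad K_\mu=\sum_{0\le k<N}a_kP^k,\qquad L_\mu=\sum_{k\ge N}a_kP^k .
\end{equation}
Thus $V=K+L$, where $K=\beta(K_0+\kappa K_\mu)\ge\beta/12$ and $L=\beta(L_0+\kappa L_\mu)$.

The matrix $P$ is that of a lazy random walk, so $0\le P^k(x,y)\le Ck^{-3/2}$, both in $\Lambda$ and in $\Z^3$. The entries of $L$ are therefore $O(\beta N^{-1/2})=o(1)$. The same holds for the entries of $K-V^\infty$ farther than $N$ from the boundary. Sites farther than $2\beta^4$ from the boundary are consequently regular, and at these sites $e^{-K(x,x)/2}=z+o(z)$.

If ${\bf E}$ is the average over a centred Gaussian field $\xi$ of covariance $L$, then
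\begin{equation}\label{SG}
Z_{\rm mon}={\bf E}Z_K(\xi),\qquad
\langle e^{i(q,\Omega)}\rangle_{\rm mon}=\frac{{\bf E}Z_K(\xi+\Omega)}{{\bf E}Z_K(\xi)} .
\end{equation}

\subsection{The vacuum energy.}

Up to a boundary term, (\ref{may}) and (\ref{rem}) give
\[
\log Z_K(\xi)=2z\sum_x\cos\xi_x+o(z)|\Lambda| .
\]
For an upper bound on $Z_{\rm mon}$ we use $\cos\xi_x\le1$. For a lower bound we use Jensen's inequality and ${\bf E}\cos\xi_x=1-o(1)$. Every limit point $\mathcal E$ of $-|\Lambda|^{-1}\log Z_{\rm mon}$ along growing cubes therefore satisfies
\begin{equation}\label{vac}
\mathcal E=-(2+o(1))z=-(2+o(1))\exp\Big[-\frac{2\pi^2v_0}{g^2}-\frac{8\pi^2\theta^2v_\mu}{\eta^2}\Big].
\end{equation}
All of the $\theta$ dependence of the vacuum energy density is contained in $\mathcal E$.

\subsection{The upper bound on the tension.}

Fix finitely supported trial fields $s$ and $\chi$, take $\Lambda$ large, and write
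\[
I=|\nabla s-j|^2+|\nabla\chi|^2+\mu^2|\chi|^2 .
\]
Let $Y_\mu=L_\mu G_\mu^{-1}=(12P/(12+\mu^2))^N$. The spectral theorem gives $0<Y_\mu\le1$ and $(1-Y_\mu)^2\le N(-\Delta+\mu^2)$. Define
\[
d=Y_0(s-\Omega)+\sk Y_\mu\chi,\qquad\psi=\Omega+d .
\]
We use (\ref{conv}) and the identity $|\nabla(s-\Omega)|^2+|j_\perp|^2=|\nabla s-j|^2$ to find
\begin{equation}\label{shift}
\beta(d,L^{-1}d)+|j_\perp|^2\le I,\qquad|\psi-s-\sk\chi|^2\le(1+\kappa)NI .
\end{equation}
Moreover $(1-Y_0)(s-\Omega)=K_0\nabla^*(\nabla s-j)$. Hence $\psi$ is supported in a fixed finite set, far from the boundary.

We shift $\xi\to\xi+d$ in the numerator of (\ref{SG}). We then apply Jensen's inequality in the Gaussian measure weighted by $Z_K(\xi)$. This measure is even, so the term linear in $\xi$ has mean zero. For the same reason,
\[
\big|\langle\cos(q,\xi+\psi)-\cos(q,\xi)\rangle\big|\le U\big((q,\psi)\big)\le|q|_1^2\sum_{x\in{\rm supp}\,q}U(\psi_x).
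\]
Combining this with (\ref{Wmon}), (\ref{may}), (\ref{rem}) and (\ref{shift}), we obtain
\[
-\log W_\Lambda\le\frac I{2\beta}+(2z+o(z))\sum_xU(\psi_x).
\]
We now replace $\psi$ by $s+\sk\chi$, using (\ref{U}) with $t=1/\beta$. The additive error is $O(z\beta N)I=o(I/\beta)$. Therefore
\begin{equation}\label{var}
-\log W\le\frac{1+o(1)}\beta\Big[\frac I2+m^2\sum_xU(s_x+\sk\chi_x)\Big].
\end{equation}

Let $(s^*,\chi^*)$ be a smooth profile admissible in (\ref{T}). In the $R_1R_2$ vertical columns through the loop we take
\[
s_x=2\pi n\,{\bf 1}_{x_3\ge1}-s^*(mx_3),\qquad\chi_x=-\chi^*(mx_3),
\]
and elsewhere we take zero. Each column contributes to the bracket in (\ref{var}) $m$ times a Riemann sum for the integral (\ref{T}), with mesh $m\to0$. The horizontal edges contribute a perimeter term.

By the continuity proved in section 2 and compactness, finitely many profiles suffice to come within $\ep/2$ of $T_n$ for all $(\kappa,\rho)$. For large $\rho$ we use one with $\chi^*=0$. The errors are therefore uniform, and the upper bound on $-\log W$ in (\ref{main}) is proved.

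\section{The tension of the axionic string.}

We now prove the opposite bound. Until section 5.5 we assume that $\rho\ge\rho_0$ for a fixed $\rho_0>0$. We choose in turn a small $\ep$, a large integer $M$ and a small $\lambda>0$, and then let $\beta\to\infty$. Constants $C'$ may depend on $\ep$, $\rho_0$ and $M$, but not on $\lambda$ or $\beta$. Set
\begin{equation}
\ell=\lfloor\ep^2/m\rfloor,\qquad\delta=m\ell,\qquad b=\ell/\beta .
\end{equation}
Then $\delta\to\ep^2$ and $2z\ell^3=b\delta^2$. Both $\ell$ and $b$ are exponentially large in $\beta$.

\subsection{Reduction to a block model.}

Divide $\Z^3$ into the blocks $\ell y+\{1,\dots,\ell\}^3$, $y\in\Z^3$. We may take $\Lambda$ to be a union of blocks, labelled by a box $\Lambda'$. The source $j$ lives on edges between blocks. Let $\bar f$ denote the block averages of a function $f$. Let $\bar j$ denote the averages of $j$ over the $\ell^2$ edges joining two adjacent blocks.

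In appendix B we construct positive definite matrices $\Gamma_\mu$ on a block $B$ such that
\begin{align}
|\nabla f-j|^2+\mu^2|f|^2\ge{}&(1-\ep)\ell\big[|\nabla\bar f-\bar j|^2+\mu^2\ell^2|\bar f|^2\big]\nonumber\\
&+\sum_B\big(f-\bar f,\Gamma_\mu^{-1}(f-\bar f)\big)_B .\label{block}
\end{align}
This holds for all $f$ and all $j$ supported between blocks. The norms in the square bracket are taken on the block lattice. We also show that $\beta(\Gamma_0+\kappa\Gamma_\mu)=K^B+L^B$, where
\begin{gather}
\log Z_{K^B}(\xi)=2z\sum_{x\in B}\cos\xi_x+o(z\ell^3),\label{KB}\\
0\le L^B\le C\beta\ell^2/\ep,\qquad{\rm Tr}\,L^B=o(\ell^3).\label{LB}
\end{gather}

Apply (\ref{block}) to each of the two fields in (\ref{Q}), and use (\ref{conv}) in each block. This gives $Q\ge Q'$, where
\begin{align*}
Q'=\min_{s,\chi\in\mathbb R^{\Lambda'}}\Big\{&(1-\ep)\ell\big[|\nabla s-\bar j|^2+|\nabla\chi|^2+\delta^2\rho^2|\chi|^2\big]\\
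&+\sum_B\big(h-u_B,(\Gamma_0+\kappa\Gamma_\mu)^{-1}(h-u_B)\big)_B\Big\}
\end{align*}
and $u_B=s_B+\sk\chi_B$. By (\ref{gin}), $W_\Lambda\le Z_{Q'}(j)/Z_{Q'}(0)$.

In this ratio the minimum over $(s,\chi)$ may be replaced by a Gaussian integral, because the determinant cancels. The sum over $h$ then factorises over the blocks. By Poisson summation, each block gives a constant times $\Theta(u_B)$, where
\[
\Theta(u)={\bf E}Z_{K^B}(u+\xi)
\]
and $\xi$ now has covariance $L^B$. We define a $2\pi$ periodic potential by $\widetilde U=1-(b\delta^2)^{-1}\log\Theta$. It satisfies
\begin{equation}\label{Ut}
(1-\ep)U-o(1)\le\widetilde U\le U+o(1).
\end{equation}
The upper bound follows from Jensen's inequality, (\ref{KB}) and (\ref{LB}). For the lower bound, (\ref{U}) gives $U(u+\xi_x)\ge(1-\ep)U(u)-\xi_x^2/2\ep$. For small $\ep$ we have $2zL^B/\ep\le C\delta^2/\ep^2\le\frac12$, and so the remaining average is
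\[
{\bf E}e^{z|\xi|^2/\ep}=\det(1-2zL^B/\ep)^{-1/2}\le e^{2z{\rm Tr}L^B/\ep}=e^{o(b\delta^2)} .
\]

We have thus shown that $W_\Lambda\le Z'(\bar j)/Z'(0)$, where $Z'(\bar j)=\int ds\,d\chi\,e^{-b\widetilde E}$ and
\begin{equation}\label{Et}
\widetilde E=\frac{1-\ep}2\big[|\nabla s-\bar j|^2+|\nabla\chi|^2+\delta^2\rho^2|\chi|^2\big]+\delta^2\sum_{x\in\Lambda'}\widetilde U(s_x+\sk\chi_x).
\end{equation}
This is a nearest neighbour model at the very low temperature $1/b$. In sections 5.2--5.4, sites, edges and plaquettes are those of the block lattice.

\subsection{Location of the string.}

Write $\bar j=2\pi nJ'+j''$, where $J'$ is the indicator of the block faces lying entirely inside the loop. There are $A'=\lfloor R_1/\ell\rfloor\lfloor R_2/\ell\rfloor$ such faces. The remainder $j''$ is bounded by $2\pi n$ and lives along the perimeter.

Decompose $s=2\pi k+r$, with $k$ integer valued and $r_x\in[-\pi,\pi)$, and put $\omega=\nabla k-nJ'$. Then $\nabla s-\bar j=2\pi\omega+\nabla r-j''$. A configuration of $Z'(\bar j)$ is specified by $(\omega,r,\chi)$. Configurations of $Z'(0)$ are specified in the same way, with $\omega=\nabla k$. For every $x\in\Z^3$ define
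\[
E_x=\frac14\sum_{e\ni x}\big[(2\pi\omega+\nabla r)_e^2+(\nabla\chi)_e^2\big]+\delta^2\Big[\frac{\rho^2}2\chi_x^2+U(r_x+\sk\chi_x)\Big],
\]
and write $E(X)=\sum_{x\in X}E_x$. From (\ref{U2}), $\rho\ge\rho_0$ and $U(r_x)\ge2r_x^2/\pi^2$, we have
\begin{equation}\label{coer}
r_x^2+\chi_x^2\le C_1E_x ,
\end{equation}
with $C_1$ depending only on $\ep$, $\rho_0$ and $\kappa_0$.

Tile the lattice with cubes of side $M$. A cube is {\it marked} if it contains an endpoint of an edge with $j''\ne0$, or a corner of a plaquette around which $J'$ has non-zero circulation. The number $p_0$ of marked cubes is at most $C(R_1+R_2)$. A cube is {\it bad} if it is marked or if its energy $E$ exceeds $\lambda$. Otherwise it is {\it good}.

Let $x$ lie in a good cube and let $e=xy$ be an edge. Then $|r_x|,|\chi_x|\le\sqrt{C_1\lambda}$ and $|(2\pi\omega+\nabla r)_e|\le2\sqrt\lambda$. Since $|r_y|\le\pi$, for small $\lambda$ we must have
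\begin{equation}\label{good}
\omega_e=0,\qquad r_y^2+\chi_y^2\le C'\lambda,\qquad|r_x+\sk\chi_x|\le\pi .
\end{equation}

We call two cubes adjacent if they touch, even at a corner. Let $X$ be the union of those connected components of bad cubes which contain a marked cube. It is finite, and we denote the number of its cubes by $p$. The other cubes adjacent to $X$ are good. There are at most $26p$ of them, and we call their union the {\it collar}. By construction,
\begin{equation}\label{size}
E(X)\ge\lambda(p-p_0),\qquad E(\text{collar})\le26\lambda p .
\end{equation}

Let $\omega_X$ be the restriction of $\omega$ to the edges with both ends in $X$. By (\ref{good}), $\omega-\omega_X$ vanishes on all edges of any plaquette with a corner in $X$. On any other plaquette, $\omega_X$ vanishes and $\omega$ has zero circulation. Hence
\begin{equation}\label{exact}
\omega-\omega_X=\nabla k'
\end{equation}
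for an integer function $k'$. This function is constant on the connected complement of $\Lambda'$, and we take it to vanish there.

\subsection{The energy of the string.}

We shall show that
\begin{equation}\label{slice}
E(X)\ge(1-\ep)\,\delta\,T_nA' .
\end{equation}
Consider one of the $A'$ vertical lines through the support of $J'$. Along it $\omega$ sums to $-n$, and by (\ref{exact}) so does $\omega_X$. The line meets $X$ in finitely many maximal runs of consecutive sites.

Take one run, and let $w$ be the sum of $\omega$ along it. To each of its sites assign the pair $(r_x+2\pi\sum\omega,\ \chi_x)$, where the sum is over the preceding edges of the run. Place the pair $(0,0)$ before the run and the pair $(2\pi w,0)$ after it. Linear interpolation with step $\delta$ gives a profile admissible for $T_w$.

On a step with increments $\Delta s$ and $\Delta\chi$, the kinetic term of (\ref{T}) equals $((\Delta s)^2+(\Delta\chi)^2)/2\delta$. By convexity, the mass term is at most its trapezoidal approximation. If $u$ is the initial value of $s+\sk\chi$, then by (\ref{U}) the last term is at most
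\[
\delta(1+\delta)U(u)+\tfrac12(1+\delta)(1+\kappa)\big((\Delta s)^2+(\Delta\chi)^2\big).
\]
The end sites of the run are next to good cubes. By (\ref{good}), the squared increments of the two added steps are at most $C'\lambda$. Summing over the steps gives
\[
\delta\,T_w\le(1+C\delta)\big(E(\text{run})+C'\lambda\big).
\]
If $w\ne0$, then $T_w\ge8/\sqrt{1+\kappa_0}$ by (\ref{Tb}). Since $\delta\to\ep^2$, taking $\ep$ and then $\lambda$ small gives $E(\text{run})\ge(1-\ep)\delta T_w$. For $w=0$ this inequality is trivial. We sum it over the runs, using (\ref{sub}), and then over the lines, to obtain (\ref{slice}).

\subsection{Removal of the string.}

Define $\zeta_x=\min\{1,\ b^{-1}+{\rm dist}_\infty(x,X)/M\}$ and consider the map
\begin{equation}\label{map}
(\omega,r,\chi)\longmapsto(\omega-\omega_X,\ \zeta r,\ \zeta\chi).
\end{equation}
By (\ref{exact}), its image is a configuration of $Z'(0)$. For fixed $X$ and $\omega_X$ the map is injective. It rescales two variables at no more than $27M^3p$ sites, so its Jacobian is at least $b^{-54M^3p}$.

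Let $\widehat E_x$ be the local energy of the image. On an edge $xy$ we have
\[
|\nabla(\zeta r)|\le\zeta_y|\nabla r|+|r_x|/M ,
\]
and likewise for $\chi$. We take $M$ large in terms of $\ep$ and $C_1$. There are three cases.

(i) If $x$ is outside $X$ and the collar, then $\zeta=1$ at $x$ and at its neighbours. None of the variables entering $E_x$ is changed.

(ii) If $x$ is in the collar, then $\omega$ vanishes on its edges. By (\ref{good}) the potential terms do not increase. Using (\ref{coer}),
\[
\widehat E_x\le(1+\ep)E_x+\frac{3(1+\ep^{-1})}{2M^2}(r_x^2+\chi_x^2)\le(1+2\ep)E_x .
\]

(iii) If $x\in X$, then $\omega-\omega_X$ vanishes on its edges. The potential terms and the edges inside $X$ contribute at most $C'b^{-2}(1+E_x)$. On an edge leading to the collar we have $\omega=0$ and $\zeta_y\le2/M$. Such edges contribute at most $C(1+C_1)M^{-2}E_x$. Hence $\widehat E_x\le\ep E_x+o(1)$.

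We distribute the action (\ref{Et}) over the sites in the same way as $E$. In case (i) its density is unchanged, since $j''$ vanishes on the edges at $x$. Elsewhere we use (\ref{Ut}). The density of the image in $Z'(0)$ is at most $\widehat E_x+o(1)$. The original density in $Z'(\bar j)$ is at least $(1-2\ep)E_x-o(1)$, with a further loss of $C'$ at sites of marked cubes. This loss comes from $(a-j'')^2\ge(1-\ep)a^2-(j'')^2/\ep$.

By (\ref{size}), the map therefore lowers $\widetilde E$ by at least
\begin{align}
&(1-3\ep)E(X)-4\ep E(\text{collar})-o(1)p-C'p_0\nonumber\\
&\qquad\ge(1-107\ep)E(X)-o(1)p-C'p_0\nonumber\\
&\qquad\ge(1-110\ep)\delta T_nA'+\frac{\ep\lambda}2p+2\pi^2\ep\sum_e\big(|\omega_{X,e}|-1\big)_+^2-C'p_0 .\label{gain}
\end{align}
In the last line we have estimated $(1-109\ep)E(X)$ by (\ref{slice}), one portion $\ep E(X)$ by (\ref{size}), and another by $|2\pi\omega+\nabla r|\ge2\pi(|\omega|-1)$.

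It remains to sum over $X$ and $\omega_X$. The set $X$ can be explored from the marked cubes with at most $26p$ yes or no questions, so there are at most $2^{26p}$ choices. It contains at most $3M^3p$ edges. For large $b$, the third term of (\ref{gain}) bounds the sum over $\omega_X$ by $4$ per edge. Changing variables by (\ref{map}) for each pair $(X,\omega_X)$, we find
\[
\frac{Z'(\bar j)}{Z'(0)}\le e^{-(1-110\ep)b\delta T_nA'+C'bp_0}\sum_{p\ge0}\Big(2^{26}\,4^{3M^3}\,b^{54M^3}e^{-b\ep\lambda/2}\Big)^p .
\]
Since $b\to\infty$, the sum is at most $2$. We also have $b\delta/\ell^2=m/\beta$ and $\ell^2A'\ge R_1R_2-\ell(R_1+R_2)$. The estimate is uniform in $\Lambda$, so
\begin{equation}\label{low}
-\log W\ge(1-110\ep)\frac m\beta T_nR_1R_2-C_*(R_1+R_2).
\end{equation}
As $\ep$ is arbitrary and $T_n\le8n$, this proves the theorem for $\rho\ge\rho_0$.

\subsection{The light axion.}

At $\kappa=0$ the loop does not depend on $\mu$, so that case is now complete. For general $\kappa$, continuity allows us to choose $\rho_0$ so that
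\[
T_n(\kappa,\rho)\le\frac{8n}{\sqrt{1+\kappa}}+\frac\ep2\qquad(\rho\le\rho_0,\ \kappa\le\kappa_0).
\]
For such $\rho$ we use $W\le W^0_{\beta'}$ from (\ref{sand}), with $\beta'=\beta(1+\kappa)$. The momentum integral for $v_\mu$ gives $v_0-v_\mu=O(\mu)$, and $\beta\mu\le\rho_0\beta m\to0$. The pure gauge theory at $\beta'$ thus has fugacity $(1+o(1))z$ and Debye mass $m'=(1+o(1))m\sqrt{1+\kappa}$. Hence
\[
\frac{8nm'}{\beta'}=\frac m\beta\Big(\frac{8n}{\sqrt{1+\kappa}}+o(1)\Big).
\]
Applying (\ref{low}) to $W^0_{\beta'}$ completes the proof of the theorem.

\section{Conclusion.}

At weak coupling the string tension of Villain QED$_3$ with a $\theta$ term is asymptotic to $T_n(\kappa,\mu/m)\,m/\beta$, uniformly in the axion mass. In the pure gauge theory the coefficient is $8n$. It is linear in the charge, whereas the variational value of \cite{BK} is $\pi^2n^2$.

Equations (\ref{main}), (\ref{Tb}) and (\ref{vac}) show exactly when $\theta$ matters. For bounded $\kappa$, the tension and the monopole vacuum energy are asymptotic to their values at $\theta=0$ if and only if $\theta^2v_\mu/\eta^2\to0$. Indeed, this condition says that the fugacity is asymptotically unchanged, and it forces $\kappa\min(1,\rho^{-2})\to0$. It holds at fixed $\theta$ when $g\eta$ is identified with the cut-off, which proves the leading order independence of $\theta$ found in \cite{BK}. It fails at fixed $\theta/\eta\ne0$ and fixed $\mu$.

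The scalar mass gap predicted in \cite{BK} at $\mu=0$ is excluded in this model by (\ref{prop}). Their squared mass $\mu^2+\kappa m^2$ is the $\chi\chi$ entry of the mass matrix of (\ref{T}), in lattice units. That matrix also has the mixing entry $\sk m^2$, and its determinant $\mu^2m^2$ vanishes at $\mu=0$, in agreement with \cite{AS}.

Our proof uses the Gaussian form of the action through (\ref{gin}). It does not cover the Wilson action or a quartic scalar potential.

\appendix
\section{The cluster expansion.}

We first show that on $\Z^3$ the single monopole is separated in energy from all other configurations. Precisely, every finitely supported integer $q$ other than $0$ and the unit charges $\pm{\bf 1}_x$ satisfies
\begin{equation}\label{gap}
e^{-\frac12(q,V^\infty q)}\le z\,e^{-\beta/25}.
\end{equation}
Since $\frac12(\frac13-v_0)>\frac1{25}$, it is enough to prove that $(q,G_0^\infty q)\ge\frac13$ and $(q,G^\infty_\mu q)\ge v_\mu$.

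If $|q|^2\ge4$, then $(q,G_\mu^\infty q)\ge4/(12+\mu^2)$. Jensen's inequality in momentum space, for the concave function $t/(1+\mu^2t)$, gives $v_\mu\le(v_0^{-1}+\mu^2)^{-1}\le4/(12+\mu^2)$. Both claims follow.

Otherwise $q$ consists of two or three unit charges. For $x\ne y$, the ratio $G^\infty_\mu(x,y)/v_\mu$ is a hitting probability for a killed random walk. It is at most its value for neighbours at $\mu=0$, which is $\alpha=1-1/(6v_0)<\frac12$. Among three charges at most two pairs have opposite signs. Thus
\[
(q,G_\mu^\infty q)\ge\min(2-2\alpha,\,3-4\alpha)\,v_\mu=\frac{v_\mu}{3v_0},
\]
and again both claims follow.

Now let $K$ be as in section 4.1. A polymer is a non-zero $q\in\Z^D$ whose support is connected by steps of length at most $N$. Two polymers are incompatible if their supports are within distance $N$. Then $Z_K(\xi)$ is the partition function of compatible polymers with weights
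\[
w(q)=e^{-\frac12(q,Kq)+i(q,\xi)},\qquad|w(q)|\le e^{-\beta|q|_1/24}.
\]

We use the theorem of Koteck\'y and Preiss \cite{KP} in the form given in \cite{Uel}. Suppose that $a\ge0$, that $\sum_q|w(q)|e^{a(q)}<\infty$, and that for every $q$
\[
\sum_{q'\text{ incompatible with }q}|w(q')|e^{a(q')}\le a(q).
\]
Then the partition function is the exponential of its absolutely convergent cluster series. Moreover, the clusters containing a given polymer $q$ have total absolute weight at most $|w(q)|e^{a(q)}$.

At most $(CN^3)^k$ polymers with $|q|_1=k$ contain a given site. A polymer incompatible with $q$ must contain one of at most $CN^3|q|_1$ sites. For large $\beta$ the hypothesis therefore holds with $a(q)=|q|_1$, even if the weights are multiplied by $e^{\beta|q|_1/48}$.

For a cluster $\gamma$, let $q_\gamma$ be the sum of its polymers, $n_\gamma$ the sum of their $\ell^1$ norms, and $D_\gamma$ the union of their supports. Let $w_\gamma$ be its weight at $\xi=0$. We separate the clusters consisting of a single unit charge and use the symmetry $q\to-q$. This gives (\ref{may}). The theorem applied to the enlarged weights gives
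\[
\sum_{\gamma:\,x\in D_\gamma}|w_\gamma|e^{\beta n_\gamma/48}\le1 ,
\]
which implies the first line of (\ref{rem}).

Put $n_0=\lceil7(1+\kappa_0)\rceil$. Since $7/48>v_0/2$, the same bound shows that clusters with $n_\gamma>n_0$ contribute $o(z)$ to (\ref{rem}). The other clusters through $x$ lie within distance $n_0N\le\beta^4$ of it. Their number is polynomial in $\beta$ and their combinatorial coefficients are bounded. If $x$ is regular, (\ref{gap}) bounds the weight of each by $Cze^{-\beta/25}$ when it has one polymer, and by $Cz^2$ when it has more. This proves the second line of (\ref{rem}).

\section{The block inequality.}

For an edge field $a$ and adjacent blocks $B$ and $B+\ell e_i$, let $\bar a$ be the average over $x\in B$ of the sum of $a$ along the straight path from $x$ to $x+\ell e_i$. For $a=\nabla f-j$ this is $\nabla\bar f-\bar j$. Every edge lies on $\ell$ such paths, so the Cauchy--Schwarz inequality gives $\ell|\bar a|^2\le|a|^2$.

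Let $\Pi$ be the following orthogonal projection on edge fields. It is the identity on edges between blocks. Inside each block it projects onto the gradients of the six polynomials $x_i$ and $x_i^2$. Within a block, the coefficient of an edge in a component of $\bar a$ is an affine function of the coordinate along that edge. Hence $\bar a$ depends only on $\Pi a$, and $\ell|\bar a|^2\le|\Pi a|^2$.

We write $|a|^2=(1-\ep)|\Pi a|^2+(a,[1-(1-\ep)\Pi]a)$ and drop the edges between blocks from the second term. It is then enough, for (\ref{block}), to show that
\begin{equation}\label{need}
(f,\Gamma_\mu^{-1}f)\le\mathcal D(f):=\big(\nabla f,[1-(1-\ep)\Pi]\nabla f\big)+\mu^2|f|^2
\end{equation}
for $f$ of mean zero on one block $B$. From here on, gradients involve only edges inside $B$.

Let $\Delta_B$ be the Neumann Laplacian, let $P_B=1+\Delta_B/12$, and let $\Pi_0$ be the projection onto constants. With $a_k$ as in (\ref{split}), the matrix $H=\sum_{k\ge0}a_k(P_B^k-\Pi_0)$ inverts $-\Delta_B+\mu^2$ on functions of mean zero and annihilates constants.

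Choose polynomials $p_1,\dots,p_6$ of mean zero whose gradients form an orthonormal basis of the range of $\Pi$ in $B$. These gradients are affine, so they are pointwise $O(\ell^{-3/2})$, and $p_i=O(\ell^{-1/2})$. The functions $\tilde p_i=-\Delta_BHp_i=p_i-\mu^2Hp_i$ are also $O(\ell^{-1/2})$, because $\mu^2(-\Delta_B+\mu^2)^{-1}$ is a stochastic matrix for $\mu>0$. Define $\Gamma_\mu=K^B_\mu+L^B_\mu$ by
\[
K_\mu^B=\sum_{0\le k<N}a_kP_B^k,\qquad
L_\mu^B=\sum_{k\ge N}a_k(P_B^k-\Pi_0)+\frac1\ep\sum_{i=1}^6\tilde p_i\tilde p_i^{\,T}.
\]
For any real $q$ we have $(q,f)=(\nabla Hq,\nabla f)+\mu^2(Hq,f)$. Since $[1-(1-\ep)\Pi]^{-1}\le1+\Pi/\ep$, it follows that
\[
2(q,f)\le\mathcal D(f)+(q,Hq)+\frac1\ep\sum_i(\tilde p_i,q)^2\le\mathcal D(f)+(q,\Gamma_\mu q).
\]
The choice $q=\Gamma_\mu^{-1}f$ gives (\ref{need}).

It remains to check (\ref{KB}) and (\ref{LB}) for $K^B=\beta(K^B_0+\kappa K^B_\mu)$ and $L^B=\beta(L_0^B+\kappa L_\mu^B)$. The normalised eigenfunctions of $-\Delta_B$ are products of cosines, labelled by $\nu\in\{0,\dots,\ell-1\}^3$. They are bounded by $\sqrt8\,\ell^{-3/2}$ and have eigenvalues at least $4|\nu|^2/\ell^2$. The first sum in $L_\mu^B$ is therefore positive semidefinite, with norm at most $\ell^2/4$. Its entries are bounded by
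\[
\frac2\ell\sum_{\nu\ne0}\frac{e^{-N|\nu|^2/3\ell^2}}{|\nu|^2}\le CN^{-1/2}.
\]
The second term of $L^B_\mu$ has entries $O(1/\ep\ell)$ and norm $O(\ell^2/\ep)$. This proves (\ref{LB}). Since $\ell\ge N$, it also shows that $K_\mu^B-H$ has entries $O(N^{-1/2})$.

Let $q^\circ=q-\Pi_0q$. The quantity $(q^\circ,G_\mu^\infty q^\circ)$ is the supremum of $2(q^\circ,f)-|\nabla f|^2-\mu^2|f|^2$ over finitely supported $f$, with all edges and sites of $\Z^3$ included. Dropping those outside $B$ raises the supremum to $(q,Hq)$. The average of $G_\mu^\infty(x,\cdot)$ over $B$ is $O(1/\ell)$. Hence
\[
(q,K^Bq)\ge(q,V^\infty q)-C\beta N^{-1/2}|q|_1^2 .
\]
The matrix $K^B$ has range at most $N$ and satisfies $K^B\ge\beta/12$. By the last inequality, every site of $B$ is regular and $e^{-K^B(x,x)/2}\le z+o(z)$. At sites farther than $N$ from the boundary of $B$ the truncated walk does not reach the boundary, so there $e^{-K^B(x,x)/2}=z+o(z)$. The other sites form a fraction $O(N/\ell)=o(1)$ of the block. Equations (\ref{may}) and (\ref{rem}) now give (\ref{KB}).

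\end{document}
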